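\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}[1]{\mathbf{P}\{#1\}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\pth}{\operatorname{path}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Longest cycles in random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $\alpha\in(0,1)$ such that, with high probability, the longest
cycle and the longest path in a uniformly random planar graph on $n$ labelled vertices both have
length $(\alpha+o(1))n$. In particular this confirms Noy's conjecture that there is a cycle of
linear length. The proof combines condensation in connectivity decompositions with Tutte cycles.
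\end{abstract}
\maketitle

\section{Introduction}

The enumeration of planar graphs by Gim\'enez and Noy \cite{gn} has led to a detailed picture of a
large random planar graph. It has a block and a $3$-connected component of linear size \cite{gnr},
its diameter is $n^{1/4+o(1)}$ \cite{cfgn}, and it has a local limit \cite{stufler}. Much less is
known about its longest cycle, which Noy \cite{noy} conjectured to have linear length. The best
lower bound I know of has order $n^{\log_3 2}$. It comes from applying a theorem of Chen and Yu
\cite{cy} to the largest $3$-connected component, and $3$-connectivity alone cannot give more
\cite{mm}.

This paper proves the conjecture, and shows further that the length of the longest cycle, divided
by $n$, converges in probability to a constant (Theorem~\ref{main}). The starting point is
Addario-Berry's treatment of block sizes in random maps \cite{ab}. There the block tree is a
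subcritical Galton--Watson tree with a heavy-tailed offspring law, and the giant block arises by
\emph{condensation}: a sum conditioned to be large has just one large term. We use this mechanism
twice. It shows that separators of any bounded order rarely cut off large pieces, although no exact
tree representation is at hand for such separators. It also lets us carry geometric information
from random maps to random planar graphs through their common $3$-connected cores.

After fixing notation, we show in Section~\ref{sec:composite} how to join many disjoint paths of a
planar graph into one cycle. That section is deterministic. Section~\ref{sec:random} verifies its
hypotheses for random planar graphs, and contains the theorem and a comparison with earlier work.

\subsection{Notation for graphs and maps}
Graphs are finite and simple. A \emph{map} is a connected multigraph embedded in the sphere, and it
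is \emph{rooted} if an oriented edge is distinguished. We write $V(G)$ for the vertex set of $G$,
and $v(G)$ and $e(G)$ for its numbers of vertices and edges. The \emph{neighbours} of a set
$X\subseteq V(G)$ are the vertices outside $X$ adjacent to $X$; they form the set $N(X)$.

A \emph{linear forest} is a union of vertex-disjoint paths. Its \emph{endpoints} are its vertices of
degree at most one. The largest numbers of vertices in a cycle and in a path of $G$ are
$\cyc(G)$ and $\pth(G)$, with $\cyc(G)=0$ for a forest.

A \emph{noose} of a map is a simple closed curve that meets the map only in vertices. For a curve
$\gamma$ we write $|\gamma|$ for the number of vertices on it, including any at its ends. An event
holds \emph{whp} if its probability tends to one.

\section{Cycles in composite planar graphs}\label{sec:composite}

Let $T$ be a $3$-connected planar graph. A connected planar graph or map $H$ is an \emph{expansion}
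of $T$ if $V(T)\subseteq V(H)$, every component of $H-V(T)$ has at most two neighbours, and two
distinct vertices of $T$ are adjacent in $T$ exactly when they are joined by a path of $H$ with no
internal vertex in $V(T)$. Such a path \emph{realizes} the edge. A connected planar graph is an
expansion of each of its $3$-connected components.

Paths realizing different edges never meet the same component of $H-V(T)$. Thus linear forests and
cycles of $T$ \emph{lift} to $H$. Conversely, by listing the vertices of $T$ that it visits, a path
of $H$ \emph{projects} to a (possibly empty) path of $T$. A cycle of $H$ containing at least three
vertices of $T$ projects to a cycle of $T$.

We quote two results on planar graphs.

\smallskip\noindent\textbf{Tutte cycles.} \emph{If two vertices $u,v$ of a planar graph $G$ lie in a
$2$-connected subgraph, then they lie on a cycle $Y$ such that every component of $G-V(Y)$ has at
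most three neighbours.}

Indeed, Sanders \cite{sanders}, extending Tutte \cite{tutte56}, proved that in a $2$-connected
planar graph there is a path with this property that has prescribed ends and contains a prescribed
edge. Apply this in the block containing $u$ and $v$, with an edge $e$ at $v$ and with ends $u,u'$,
where $uu'\ne e$ is an edge. Then add $uu'$.

\smallskip\noindent\textbf{Paths across a disc} (Robertson and Seymour \cite{rs}). \emph{Let a
multigraph be drawn in a closed disc, meeting the boundary only in vertices. Let $\Pi$ be a
non-crossing family of disjoint sets, each consisting of one or two boundary vertices. Consider
simple arcs $\gamma$ in the closed disc that have both ends on the boundary, meet the boundary
finitely often, and meet the drawing only in vertices. Let $d(\gamma)$ be the number of members of
$\Pi$ that meet both closed boundary arcs between the ends of $\gamma$. If $|\gamma|\ge d(\gamma)$
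for all such $\gamma$, then there are disjoint paths whose sets of ends are the members of $\Pi$.}

\smallskip
A \emph{neck} in a map is a sequence of closed discs $\Delta_0,\ldots,\Delta_h$, each in the interior
of the next, such that $\partial\Delta_0$ is a noose, the other boundaries are cycles of the map, and
\[
h=6|\partial\Delta_0|+10 .
\]
Its \emph{head} is the set of vertices in $\inte\Delta_0$ and its \emph{body} is the set of vertices
in $\Delta_h$.

The next definition records what we need from a neck without reference to an embedding. A
\emph{pouch} in a graph consists of vertex sets $X\subseteq U_1\subseteq\cdots\subseteq U_5$ and
cycles $O_1,\ldots,O_4$ such that:
\begin{itemize}
\item[(i)] $N(U_j)\subseteq V(O_j)\subseteq U_{j+1}\setminus U_j$ for $1\le j\le4$;
\item[(ii)] if a linear forest $F$ meets $X$ and has no endpoint in $U_5$, then some cycle with all
its vertices in $U_1$ contains every edge of $F$ incident with $X$.
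\end{itemize}
The \emph{head} of the pouch is $X$ and its \emph{body} is $U_5$.

\begin{lemma}\label{neck}
Let the map $H$ be an expansion of $T$. Suppose $H$ has a neck whose head meets $V(T)$ and whose body
does not contain $V(T)$. Then $T$ has a pouch whose head and body are the intersections with $V(T)$
of those of the neck.
\end{lemma}

\begin{proof}
Write $p=|\partial\Delta_0|$. Let $X$, $U_j$ ($j\le4$) and $U_5$ be the sets of vertices of $T$ in
$\inte\Delta_0$, $\inte\Delta_{6p+6+j}$ and $\Delta_h$, respectively.

Fix $j\le4$ and put $O=\partial\Delta_{6p+6+j}$. Suppose an edge $xy$ of $T$ has its ends strictly on
opposite sides of $O$. Then $O$ meets the interior of a path realizing $xy$. Since it avoids $x$ and
$y$, it lies in a component of $H-V(T)$ with neighbours $x,y$. But then the lift of an $x$--$y$ path
in $T-xy$ avoids $O$, which is impossible. So $V(O)\cap V(T)$ separates $U_j$ in $T$ from the
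vertices on the other side of $O$. Both sides are nonempty, so $O$ contains at least three vertices
of $T$. Its projection $O_j$ satisfies (i).

To prove (ii), we first choose a better noose. Consider closed discs $\Delta$ bounded by nooses with
$\Delta_0\subseteq\Delta\subseteq\inte\Delta_{6p+6}$. The \emph{level} of $\Delta$ is the least
$l\ge0$ with $\Delta\subseteq\inte\Delta_{l+1}$. Choose $\Delta$ to minimize $6|\partial\Delta|+l$.
Comparison with $\Delta_0$ gives $l\le6p$. Let $H_0$ be the part of $H$ in
$\Delta_{6p+6}\setminus\inte\Delta$, viewed as drawn in the closed disc complementary to
$\inte\Delta$. Let $\gamma$ be an arc for $H_0$ as in the Robertson--Seymour theorem. We claim that
\begin{equation}\label{taut}
\text{if $|\gamma|\le5$, then some arc $\beta$ of $\partial\Delta$ with the same ends has
$|\beta|\le|\gamma|$.}
\end{equation}
Such a $\gamma$ cannot meet all six cycles $\partial\Delta_{l+1},\ldots,\partial\Delta_{l+6}$. So it
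lies in $\inte\Delta_{l+6}$, and meets $H$ only in vertices. If it meets $\partial\Delta$ only at its
ends, then replacing one of the two arcs $\beta$ by $\gamma$ gives a larger disc, of level at most
$l+5$, with $|\partial\Delta|-|\beta|+|\gamma|$ boundary vertices. Minimality forces
$|\beta|\le|\gamma|$. In general, split $\gamma$ where it meets $\partial\Delta$ and apply this to
each piece. The resulting boundary arcs form a connected set that contains the ends of $\gamma$ and
at most $|\gamma|$ vertices. This proves \eqref{taut}.

Now let $F$ be as in (ii), and lift it to $H$. The edges of the lift that lie in $\Delta$ form
$k\ge1$ disjoint paths, with ends $x_1,\ldots,x_{2k}$ listed in order around $\partial\Delta$. Pair
$x_{2i-1}$ with $x_{2i}$ for each $i$. Regarded as extra edges, these pairs close the paths into a
collection of cycles. As long as two consecutive outermost pairs $\{x_a,x_{2i}\}$ and
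$\{x_{2i+1},x_b\}$ belong to different cycles, replace them by $\{x_a,x_b\}$ and
$\{x_{2i},x_{2i+1}\}$. This merges the two cycles. Every cycle always contains an outermost pair, so
the procedure ends with a single cycle. The final pairing is non-crossing, and each point of
$\partial\Delta$ lies in at most two of the closed intervals $[x_a,x_b]$, $a<b$, spanned by its pairs.

Let $\Pi$ consist of these pairs, together with a singleton for each internal vertex of the $k$ paths
that lies on $\partial\Delta$. A member counted by $d(\gamma)$ spans an interval containing an end of
$\gamma$, so $d(\gamma)\le6$. Also $d(\gamma)\le|\beta|$ for both boundary arcs $\beta$ between the
ends of $\gamma$. By \eqref{taut}, we have $d(\gamma)\le|\gamma|$ in all cases. The disjoint paths of
$H_0$ given by the Robertson--Seymour theorem join the $k$ paths into one cycle $Z$ in
$\Delta_{6p+6}$.

Finally, let $x\in X$ have neighbours $y,y'$ in $F$. At $x$, the cycle $Z$ uses the first edges of
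the paths realizing $xy$ and $xy'$. The next vertices of $T$ along $Z$ in the two directions must
therefore be $y$ and $y'$. So the projection of $Z$ is a cycle as required in (ii).
\end{proof}

Each pouch gathers the paths passing through its head into one cycle. We next join these cycles
together.

\begin{proposition}\label{stitch}
Let $T$ be a $3$-connected planar graph with $r$ pouches whose bodies are disjoint and have at most
$R$ vertices each. Let $W$ be the set of vertices in none of their heads. Let $s\ge4$ and $L\ge1$ be
integers, and let $B\subseteq V(T)$ have the following property: whenever $|S|<s$ and two paths with
at least $L$ vertices each lie in different components of $T-S$, one of them has all its vertices
in $B$.

Then for every linear forest $F$ in $T$ with at most $f$ components, some cycle of $T$ contains all
but at most
\[
|W|+(2f+1)R+sLr+|B|+3v(T)/s
\]
edges of $F$.
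\end{proposition}

\begin{proof}
At most $|W|$ edges of $F$ are incident with no head. Ignore the pouches whose heads miss $F$.
Discard those whose bodies contain an endpoint of $F$, at a cost of at most $2fR$ edges. In the
$i$'th remaining pouch let $Z_i$ be a cycle given by (ii). Discard this pouch as well if
$|V(Z_i)\setminus B|<sL$; this costs at most $sLr+|B|$ edges in total. If at most one pouch is left,
we lose at most $R$ more edges and any cycle of $T$ will do. Assume then that at least two are left,
and number them $1,2,\ldots$.

If $|S|<s$, then fewer than $sL$ vertices of $Z_i$ lie in $S$ or in components of $Z_i-S$ with fewer
than $L$ vertices. So $Z_i-S$ contains a path with at least $L$ vertices, not all in $B$. By the
hypothesis on $B$ and Menger's theorem, any two of the cycles $Z_i$ are joined by $s$ disjoint paths.

In particular there are $s$ disjoint paths within the $i$'th body that start on $Z_i$, do not meet
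$Z_i$ again, and meet all four cycles $O_1,\ldots,O_4$ of that pouch. Choose four of them whose
starting points lie on an arc $A_i$ of $Z_i$ with at most $3e(Z_i)/s$ edges, and call them
\emph{spokes}. Form a minor $T^*$ of $T$ as follows. In each remaining pouch, delete the vertices of
$U_1$ that lie neither on $Z_i$ nor on a spoke, contract $Z_i$ to a vertex $z_i$, and delete all
edges at $z_i$ except the first edges of the spokes.

Let $S\subseteq V(T^*)$ with $|S|\le3$. In the $i$'th pouch choose one of the four cycles that avoids
$S$. Call it $O^i$, and write $U^i$ for the corresponding set $U_j$. We claim that
\begin{equation}\label{onecomp}
\text{one component of $T^*-S$ contains every $O^i$ and every $z_i\notin S$.}
\end{equation}
Take a path of $T$ from $Z_i$ to $Z_j$ that avoids $S\cap V(T)$, and remove its vertices in
$\bigcup_lU^l$. The remaining subpaths lie in $T^*-S$. By (i), the first starts on $O^i$, the last
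ends on $O^j$, and any two consecutive ones meet a common cycle $O^l$. So $O^i$ and $O^j$ lie in the
same component. If $z_i\notin S$, then some spoke avoids $S$ and joins $z_i$ to $O^i$. This proves
\eqref{onecomp}.

By \eqref{onecomp}, the nonadjacent vertices $z_1,z_2$ lie in a $2$-connected subgraph of $T^*$. Let
$Y$ be a Tutte cycle through them. Suppose some $z_i$ lies in a component $K$ of $T^*-V(Y)$. Applying
\eqref{onecomp} with $S=N(K)$ shows that $K$ contains $O^1$. But $Y$ meets $O^1$, since $O^1$
separates $z_1$ from $z_2$. This contradiction shows that $Y$ contains every $z_i$.

At $z_i$ the cycle $Y$ uses two spokes, which start at distinct vertices of $A_i$. Replace $z_i$ by
the path of $Z_i$ between these vertices that includes all edges outside $A_i$. The result is a
cycle of $T$, and this last step loses at most $3v(T)/s$ edges.
\end{proof}

\section{Random planar graphs}\label{sec:random}

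Let $G_n$ be uniformly distributed over the connected planar graphs on $\{1,\ldots,n\}$, and let
$c_n$ be the number of such graphs. By \cite{gn}, there are $c,\rho>0$ with
\begin{equation}\label{count}
c_n\sim c\,n^{-7/2}\rho^{-n}n!\,.
\end{equation}
Let $T_n$ be the largest $3$-connected component of $G_n$. By \cite{gnr}, there is $\kappa>0$ such
that whp $v(T_n)\ge\kappa n$, and whp every block of $G_n$ has fewer than $0.96n$ vertices.

A \emph{branch} of a connected planar graph $G$ is a pair $(X,S)$ of disjoint vertex sets, with
$S\ne\emptyset$ and $N(X)\subseteq S$, such that each of $G[X\cup S]$ and $G-X$ remains planar when a
new vertex adjacent to all of $S$ is added. Its \emph{size} is $|X|$, which may be zero, and its
\emph{order} is $|S|$. The complementary pair $(V(G)\setminus(X\cup S),S)$ is then also a branch.
A vertex of $G_n$ is \emph{$(s,L)$-buried} if it lies in $X$ for some branch $(X,S)$ with $|S|\le s$
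and $L\le|X|\le n/2$.

Our condensation estimate compares the two sides of a branch with two independent heavy-tailed
summands conditioned on their sum.

\begin{proposition}\label{condense}
Fix $s$. Uniformly in $0\le m\le n/2$, the expected number of branches of $G_n$ of size $m$ and order
at most $s$ is $O(n(m+1)^{-5/2})$. Hence the expected number of $(s,L)$-buried vertices is
$O(nL^{-1/2})$, uniformly in $L$.
\end{proposition}

\begin{proof}
Fix the order $j\le s$ and put $m'=n-m-j$. There are $n!/(m!\,j!\,m'!)$ choices of $X$ and $S$. The
two graphs obtained by adding a new vertex are connected and planar, and together they determine
$G$. In the first, the new vertex has a prescribed neighbourhood of size $j$, so by symmetry there
are at most $c_{m+j+1}/\binom{m+j}{j}$ possibilities. The same holds for the second, with $m'$ in
place of $m$. By \eqref{count}, the expected number of branches is at most
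\[
\frac{n!\,j!}{c_n}\cdot\frac{c_{m+j+1}}{(m+j)!}\cdot\frac{c_{m'+j+1}}{(m'+j)!}
=O\bigl(n^{7/2}(m+1)^{-5/2}(m'+1)^{-5/2}\bigr).
\]
This gives the first assertion. For the second, multiply by $m$ and sum over $m\ge L$.
\end{proof}

\begin{corollary}\label{linear}
There is $a>0$ such that $\p{\cyc(G_n)\ge an}\ge1/2$ for all large $n$.
\end{corollary}

\begin{proof}
Consider pairs of vertices contained in $X\cup S$ for some branch with $|S|\le3$ and $|X|\le n/2$. By
Proposition~\ref{condense} their expected number is $O(n^{3/2})$. So whp some two vertices $u,v$ of
$T_n$ do not form such a pair. Let $Y$ be a Tutte cycle of $G_n$ through $u$ and $v$.

Group the components of $G_n-V(Y)$ as follows. A component with three neighbours forms a group on its
own, and the others are grouped according to their sets of neighbours. By Euler's formula there are
at most $v(Y)$, $3v(Y)$ and $2v(Y)$ groups with one, two and three neighbours, respectively.

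If $X$ is the vertex set of a group and $S=N(X)$, then $(X,S)$ is a branch. On the side $G_n-X$, the
new vertex is obtained by contracting a component of the group. On the other side, contract $Y$ to a
vertex, an edge or a triangle on $S$. There is then room for the new vertex, since in the last case
$X$ is connected and occupies only one side of the triangle.

No group has more than $n/2$ vertices, since otherwise the complementary branch would contradict the
choice of $u,v$. Fix $L$ so that with probability at least $2/3$, at most $n/2$ vertices are
$(3,L)$-buried. When this also holds we have $n\le(1+6L)v(Y)+n/2$.
\end{proof}

The following theorem is our main result.

\begin{theorem}\label{main}
There is a constant $\alpha\in(0,0.96]$ such that, as $n\to\infty$,
\[
\frac{\cyc(G_n)}{n}\to\alpha\qquad\text{and}\qquad\frac{\pth(G_n)}{n}\to\alpha
\]
in probability. The same limits hold for a uniformly random planar graph on $\{1,\ldots,n\}$ that is
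not required to be connected.
\end{theorem}

The proof needs one more definition. A graph with $k$ edges is \emph{$(\delta,R)$-covered} if it has a
family of at most $\delta k$ pouches, with disjoint bodies of at most $R$ vertices each, whose heads
contain all but at most $\delta k$ vertices. For maps the term has the same meaning, with necks in
place of pouches. Proposition~\ref{cover}, below, states that for every $\delta>0$ there is $R$ such
that $T_n$ is whp $(\delta,R)$-covered.

\begin{proof}[Proof of Theorem~\ref{main}]
We first identify $\alpha$. For an integer $K\ge1$ let
\[
\phi_K(G)=\max_F\,\bigl(v(F)-K\cdot\#\{\text{components of }F\}\bigr),
\]
where $F$ ranges over the linear forests in $G$, including the empty one. This parameter is additive
over components. Adding or deleting an edge changes it by at most $K$, and deleting all edges at a
vertex changes it by at most $K+1$.

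We use two known facts. Stufler \cite[Theorem 1.1]{stufler} proved that for each $r$, the empirical
distribution of the radius-$r$ neighbourhoods of the vertices of $G_n$ converges in probability to a
deterministic probability distribution. Newman and Sohler \cite{ns} proved that for all $d$ and
$\varepsilon>0$ there are $r$ and $\delta>0$ with the following property. If two planar graphs of
maximum degree at most $d$ have the same sufficiently large number $N$ of vertices, and their
empirical distributions of radius-$r$ neighbourhoods are within $\delta$ in total variation, then
they can be made isomorphic by changing at most $\varepsilon N$ edges.

Take $G_n$ and $G_{n'}$ independent, and in each delete all edges at vertices of degree more than
$d$. This changes $\phi_K/v$ by at most $6(K+1)/d$, and the neighbourhood distributions still
converge. Apply the Newman--Sohler theorem to $n'$ disjoint copies of the first graph and $n$
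disjoint copies of the second. Since $d$ and $\varepsilon$ are arbitrary,
$\phi_K(G_n)/n-\phi_K(G_{n'})/n'\to0$ in probability as $n,n'\to\infty$. The two terms are bounded
and independent, so $\phi_K(G_n)/n$ converges in probability to a constant $\alpha_K$. Set
\[
\alpha=\inf_K\alpha_K .
\]
As $\cyc(G)\le\pth(G)\le\phi_K(G)+K$ for every $K$, the upper bounds in the theorem follow.

For the lower bound, fix $\varepsilon>0$ and choose constants in the following order. By
Proposition~\ref{condense}, take $L_0$ so that with probability at least $1-\varepsilon$, at most
$\varepsilon n$ vertices are $(2,L_0)$-buried. Put $\eta=\varepsilon/L_0$ and take
$s\ge\max(4,3/\eta)$. Take $L$ so that with probability at least $1-\varepsilon$, at most $\eta n$
vertices are $(s,L)$-buried. Put $\delta=\eta/(3sL)$ and take $R$ from Proposition~\ref{cover}.
Finally take $K\ge3R/\eta$.

Each component of $G_n-V(T_n)$, together with its set of neighbours, is a branch of order at most
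two. Whp none has more than $n/2$ vertices. Otherwise the complementary branch would have size
between $\kappa n-2$ and $n/2$, and the expected number of such branches is $O(n^{-1/2})$. From now on
assume this, assume the two bounds on buried vertices, and assume that $T_n$ is $(\delta,R)$-covered.
These events together have probability at least $1-2\varepsilon-o(1)$.

Let $B$ be the set of $(s,L)$-buried vertices that lie in $T_n$. It has the property required in
Proposition~\ref{stitch}. To see this, suppose that $|S|<s$ and that $S$ separates two paths of
$T_n-S$ with at least $L$ vertices each. Then $S$ separates their lifts in $G_n$. Let $S'$ be a
minimal subset of $S$ that does so, and let $X,X'$ be the components of $G_n-S'$ containing the
lifts. Minimality gives $N(X)=N(X')=S'$. By contracting $X$ or $X'$ we see that $(X,S')$ and
$(X',S')$ are both branches. One of them has size at most $n/2$, so one of the paths lies in $B$.

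Let $F$ attain $\phi_K(G_n)$. It has $f\le n/K\le\eta n$ components. Its projection $F'$ is a linear
forest in $T_n$ with at most $f$ components. Since $e(T_n)\le3n$, for large $n$ each of the five
terms in Proposition~\ref{stitch} is at most $\eta n$. So some cycle of $T_n$ misses at most
$5\eta n$ edges of $F'$. Lift it to a cycle $Y$ of $G_n$, realizing edges of $F'$ by the
corresponding subpaths of $F$.

A vertex of $F'$ not on $Y$ is isolated in $F'$ or incident with a missed edge, so there are at most
$11\eta n$ of these. A component of $F-V(T_n)$ lies on $Y$ unless it contains an endpoint of $F$ or
corresponds to a missed edge. There are at most $7\eta n$ such exceptions, and each either has fewer
than $L_0$ vertices or consists of $(2,L_0)$-buried vertices. Therefore
\[
\cyc(G_n)\ge v(F)-11\eta n-7\eta L_0n-\varepsilon n\ge\phi_K(G_n)-19\varepsilon n .
\]
Since $\alpha_K\ge\alpha$ and $\varepsilon$ is arbitrary, both limits follow.

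Corollary~\ref{linear} gives $\alpha>0$, and $\alpha\le0.96$ because a cycle lies in a single block.
Finally, the largest component of a uniformly random planar graph has $n-O(1)$ vertices in
probability \cite{gnr}, and given its vertex set it is a uniformly random connected planar graph.
This proves the last assertion.
\end{proof}

\begin{proposition}\label{cover}
For every $\delta>0$ there is $R$ such that $T_n$ is whp $(\delta,R)$-covered.
\end{proposition}

We deduce this from a lemma about maps. Fix $t>0$, and give a rooted map $H$ the weight
$t^{v(H)-1}z_*^{e(H)}$, where $z_*$ is the radius of convergence of
\[
\mathsf M(z)=\sum_Ht^{v(H)-1}z^{e(H)}.
\]
The sum includes the map with one vertex and no edges.

\begin{lemma}\label{maps}
The rooted maps with $m$ edges have total weight $\Theta(m^{-5/2})$. For every $\delta>0$ there are
$R$ and $b>0$ such that those which are not $(\delta,R)$-covered have total weight $O(e^{-bm})$.
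\end{lemma}

\begin{proof}
We recall the encoding of maps by labelled trees; see \cite{cs,legall}. Colour the vertices of $H$
black, put a white vertex in each face, and join it to every corner of that face. The new edges form
a quadrangulation $Q$ with $m$ faces and $m+2$ vertices, and the edges of $H$ are the black diagonals
of its faces. Distinguish a vertex $v_*$ of $Q$. Schaeffer's bijection encodes $(Q,v_*)$ by a rooted
plane tree on $V(Q)\setminus\{v_*\}$, with integer labels $\ell$ that differ by at most one along
edges. We give the root label $0$ or $1$, so that black vertices have even labels; this bit accounts
for the orientation of the root edge. To recover $Q$, join each corner of the tree to its
\emph{successor}, which is the next corner in cyclic contour order with label one less, or $v_*$ if
there is none. We set $\ell(v_*)=\min\ell-1$. Each face of $Q$ contains exactly one edge of the tree.

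The \emph{type} of a vertex is the parity of its label. Give each vertex of type $0$ weight $t$ and
each edge weight $z$. The generating functions of trees with roots of types $0$ and $1$ satisfy
\[
f_0=t+zf_0(f_0+2f_1),\qquad f_1=1+zf_1(f_1+2f_0).
\]
By the Drmota--Lalley--Woods theorem \cite[Theorem VII.6]{fs}, they have a common radius of
convergence, at which their $m$'th terms are of order $m^{-3/2}$. Each map corresponds to $m+2$ trees,
whose weights agree with its own up to a bounded factor. So this radius is $z_*$, and the first
assertion follows.

Normalized at $z=z_*$, the weights define the laws $P_0,P_1$ of an irreducible two-type
Galton--Watson tree with geometric numbers of children. It is critical, being almost surely finite
with infinite mean size. The probability that it has at least $x$ vertices is $\Theta(x^{-1/2})$.
Given the types, label increments are zero between vertices of equal type and are independent fair
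signs otherwise. It suffices to show that, conditionally on the tree having $m$ edges, the map is
$(\delta,R)$-covered with probability $1-O(e^{-bm})$.

Write $\tau_u$ for the subtree formed by a vertex $u$ and its descendants, and $|\tau_u|$ for its
number of vertices. We call such subtrees \emph{fringe} subtrees, and regard their labels modulo a
common even shift. Put $p(u)=1+\ell(u)-\min_{\tau_u}\ell$. Fix a small $\varepsilon>0$. Say that
$\tau_u$ is \emph{good} if $u$ has a descendant $u'$ with
\begin{equation}\label{good}
\ell(u')-\ell(u)\ge40\,p(u')\qquad\text{and}\qquad|\tau_u|-|\tau_{u'}|\le\varepsilon|\tau_u| .
\end{equation}

\smallskip\emph{Good subtrees give necks.} Let $u$ be neither the root nor a leaf, and suppose that
some vertex of minimum label in the tree lies outside $\tau_u$. Follow successors from the first and
from the last corner of $u$. The first chain stays in $\tau_u$ down to the label $\min_{\tau_u}\ell$.
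After its initial vertex, the second stays outside $\tau_u$ down to that label. At the next step they
reach the same corner, or both reach $v_*$. They therefore form a cycle $\nu_u$ of $Q$ of length
$2p(u)$, with labels in $[\ell(u)-p(u),\ell(u)]$. This is a noose of $H$ with $p(u)$ vertices. It
crosses the tree only at $u$, so it bounds a disc made up of the faces that contain edges of
$\tau_u$. This disc contains $\tau_u$, and every vertex in its interior belongs to $\tau_u$. (Such
discs are the slices of \cite{legall}.)

Suppose also that $\tau_u$ is good, with $u'$ as in \eqref{good}, and write $p=p(u')$. Let $j$ be even
with $\ell(u)<j<\ell(u')-p$. Label each face of $H$ by its white vertex. The edges of $H$ that separate
a face of label less than $j$ from a face of label more than $j$ have both ends labelled $j$. They
form a subgraph with even degrees, hence an edge-disjoint union of cycles, and they avoid $\nu_u$ and
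$\nu_{u'}$. A path in the dual of $H$ from a white vertex of $\nu_u$ to one of $\nu_{u'}$ crosses these
edges an odd number of times. So one of the cycles separates $\nu_u$ from $\nu_{u'}$.

Different values of $j$ give disjoint cycles, and there are at least $(39p-2)/2\ge6p+10$ values.
We obtain a neck with $\partial\Delta_0=\nu_{u'}$ and with body contained in $\tau_u$. Since
$p\le\ell(u')-\ell(u)\le|\tau_u|-|\tau_{u'}|$, its head contains all but at most
$2\varepsilon|\tau_u|$ black vertices of $\tau_u$. Note also that $|\tau_u|\ge1/\varepsilon$.

\smallskip\emph{A typical vertex lies in a good subtree.} Let $(\mu_{ij})$ be the mean offspring
matrix, and let $\pi$ be the probability vector with $\pi\mu=\pi$. For a labelled tree $\tau$ with root
of type $i$, set $q(\tau)=\pi_iP_i(\tau)$. Following \cite{aldous}, we build the tree seen from a
typical vertex $v_0$, with ancestors $v_1,v_2,\ldots$. The subtree $\tau_{v_0}$ has law $q$. Given that
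$v_k$ has type $j$, its parent has type $i$ and offspring list $w$, with $v_k$ in a specified position
of type $j$, with probability $\pi_i\zeta_i(w)/\pi_j$. Here $\zeta_i$ is the offspring law, including
label increments. The siblings of $v_k$ carry independent Galton--Watson trees, which we call
\emph{side trees}. By telescoping, $(\tau_{v_k},v_0)$ equals $(\tau,v)$ with probability $q(\tau)$
whenever $v$ has depth $k$ in $\tau$.

The types of the $v_k$ form an irreducible Markov chain. By the law of large numbers, along $k$
consecutive steps the numbers of type changes and of side trees are whp of order $k$. The tail of the
tree size shows that the number of vertices added in these steps, divided by $k^2$, is tight in
$(0,\infty)$. The labels of $v_0,\ldots,v_k$ vary by $O(\sqrt k)$ in probability, by Doob's
inequality.

For the side trees we use Miermont's invariance principle \cite[Theorem 3]{miermont}, which applies
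to critical irreducible multitype trees with exponential offspring moments and bounded, centred,
nondegenerate increments. It implies that in a sequence of independent trees with a fixed root type,
the labels of the first $x$ vertices in depth-first order, relative to their roots, are $O(x^{1/4})$ in
probability. Apply this to the side trees of each type, with $x$ of order $k^2$. We conclude that the
events
\[
E_k(C)=\{|\tau_{v_k}|\ge k^2/C,\ p(v_k)\le C\sqrt k\}
\]
satisfy $\liminf_k\p{E_k(C)}\to1$ as $C\to\infty$.

Let $A$ be the event that some $\tau_{v_k}$ is good. Fix $C$, and condition on a value of
$(\tau_{v_k},v_0)$ for which $E_k(C)$ holds. If $\theta>0$ is small enough and $k$ is large, then with
probability at least $1/2$ the next $\lfloor\theta k\rfloor$ steps add at most $\varepsilon k^2/C$
vertices and include a number of type changes of order $k$. The signs at these changes are independent
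of this event. By the central limit theorem, they make the label drop by at least $40C\sqrt k$ with
probability bounded away from zero, and then $A$ occurs, with $u'=v_k$. By L\'evy's zero--one law, $A$
occurs almost surely on the event that $E_k(C)$ holds infinitely often. Letting $C\to\infty$ gives
$\p{A}=1$.

For a good tree $\tau$, let $g(\tau)$ count its vertices that lie in no smaller good fringe subtree.
Decomposing $A$ according to the first good $\tau_{v_k}$ gives
$\sum_{\tau\text{ good}}q(\tau)g(\tau)=1$. Choose $R$ so that
\begin{equation}\label{mass}
\sum_{\tau\text{ good},\,|\tau|\le R}q(\tau)g(\tau)>1-\varepsilon .
\end{equation}

\emph{Concentration.} Reveal offspring in depth-first order in a sequence of independent trees with a
fixed root type. Among the first $m+1$ vertices, let $n_i$ be the number of type $i$, and let $n_\tau$ be
the number whose fringe subtree is a given tree $\tau$. Fix $\xi>0$. Outside an event of exponentially
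small probability, the following two estimates hold.

First, the number of type-$j$ children of these vertices is within $\xi m$ of $\sum_in_i\mu_{ij}$.
Indeed, the difference is a martingale whose increments have uniformly bounded conditional exponential
moments. Second, $n_\tau$ is within $\xi m$ of $n_iP_i(\tau)$, where $i$ is the root type of $\tau$.
Indeed, whether a vertex has fringe subtree $\tau$ is decided within $|\tau|$ steps, so Azuma's
inequality applies along each residue class modulo $|\tau|$.

Conditioning the first tree to have $m$ edges costs only a polynomial factor. Under this conditioning,
the first estimate gives $|n_j-\sum_in_i\mu_{ij}|\le\xi m+1$, so $n_i=\pi_im+O(\xi m+1)$. The second
then gives $n_\tau=q(\tau)m+O(\xi m+1)$.

The number of vertices lying in good fringe subtrees with at most $R$ vertices is the finite sum
$\sum n_\tau g(\tau)$, over the same trees as in \eqref{mass}. Taking $\xi$ small, it exceeds
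$(1-\varepsilon)m$ with probability $1-O(e^{-bm})$. The maximal such subtrees are disjoint, and there
are at most $\varepsilon(m+1)$ of them. At most one contains all vertices of minimum label, and the
others give necks. The heads of these necks miss at most $3\varepsilon m+O(1)$ black vertices. Taking
$\varepsilon\le\delta/4$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
A \emph{network} is a graph with two poles that becomes $2$-connected and planar when an edge between
the poles is added; a single edge is a network. A connected planar graph with $3$-connected component
$T$ is obtained by replacing the edges of $T$ by networks, and then attaching a rooted connected planar
graph at every vertex of the resulting block.

Let $\mathsf C(x)=\sum c_nx^n/n!$, and let $\mathsf D(x)$ be the exponential generating function of
networks, counted by non-pole vertices. Put $t=\rho\,\mathsf C'(\rho)$ and $y_0=\mathsf D(t)$, and let
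\[
\mathsf H(y)=\sum_Tt^{v(T)-2}y^{e(T)-1},
\]
the sum being over rooted $3$-connected maps. It is shown in \cite{gn} that $t$, $y_0$ and
$\mathsf H(y_0)$ are finite; see also \cite[Section 3]{gnr}. By the construction just described and
\eqref{count}, for any family $\mathcal A$ of isomorphism classes of $3$-connected planar graphs,
\begin{equation}\label{graphside}
\p{T_n\in\mathcal A}=O(n^{7/2})\sum_{T\in\mathcal A}t^{v(T)}y_0^{e(T)} .
\end{equation}

We compare this with maps weighted using the same $t$. Let $\mathsf N(w)$ count rooted nonseparable
maps with at least two edges, with weight $w$ per non-root edge and $t$ per vertex not on the root
edge. Put $\mathsf B(w)=1+(1+t)w+tw\mathsf N(w)$ and $w(z)=z\mathsf M(z)^2$. Tutte's decompositions
\cite{tutte63}, first into blocks and then into series, parallel and $3$-connected parts, give
\begin{equation}\label{tutte}
\mathsf M(z)=\mathsf B(w(z)),\qquad
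\mathsf N=w+\frac{t\mathsf N^2}{1+t\mathsf N}+\frac{\mathsf N^2}{1+\mathsf N}+\mathsf H(\mathsf N).
\end{equation}

We check that condensation occurs at both levels. Write $w_*=w(z_*)$. By Lemma~\ref{maps},
$\mathsf M'(z_*)$ is finite, and hence so are $w'(z_*)$, $\mathsf B'(w_*)$ and $\mathsf N'(w_*)$. The
inverse of $w(z)$ is $w/\mathsf B(w)^2$, which therefore has positive derivative at $w_*$.
Equivalently $2w_*\mathsf B'(w_*)/\mathsf B(w_*)<1$: the weighted version of the block tree of
\cite{ab} is subcritical. If $\mathsf B$ were analytic at $w_*$, then $w(z)$ would be analytic at
$z_*$ by the inverse function theorem, contrary to Pringsheim's theorem. So $\mathsf B$ and
$\mathsf N$ have radius of convergence $w_*$.

In the same way, the second equation in \eqref{tutte} expresses $w$ as a function of $\mathsf N$, with
positive derivative at $y_*=\mathsf N(w_*)$. Since $\mathsf N$ is singular at $w_*$, the series
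$\mathsf H$ cannot converge beyond $y_*$. Hence
\[
y_0\le y_* .
\]

Now take a rooted $3$-connected map $T$ with $k$ edges. Replace each non-root edge by a map counted by
$\mathsf N$, with its root edge deleted. Then insert an arbitrary rooted map in the corner following
each of the two half-edges of every new edge. The result is an expansion of $T$, and by uniqueness of
the decompositions behind \eqref{tutte} it determines $T$ and all the choices made. These expansions
have total weight $z_*t^{v(T)-1}y_*^{k-1}$.

Under the normalized weights, the number of edges of the expansion is one plus a sum of $k-1$
independent identically distributed variables. Their mean is finite, since $\mathsf N'(w_*)w'(z_*)$ is.
By Markov's inequality there is a constant $J$ such that expansions with at most $Jk$ edges carry at
least half the weight.

Take $R$ from Lemma~\ref{maps}, applied with $\delta/J$. Suppose that $v(T)>R$ and that the underlying
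graph of $T$ is not $(\delta,R)$-covered. By Lemma~\ref{neck}, no map that is an expansion of $T$ with
at most $Jk$ edges is $(\delta/J,R)$-covered. So for large $k$, summing over the $3$-connected planar
graphs with $k$ edges that are not $(\delta,R)$-covered,
\[
\sum_Tt^{v(T)}y_0^{k}=O\Bigl(\sum_{m\ge k}e^{-bm}\Bigr)=O(e^{-bk}).
\]
Sum this over $k\ge\kappa n$ and apply \eqref{graphside}. Since $e(T_n)\ge\kappa n$ whp, the
proposition follows.
\end{proof}

\noindent\textbf{Remarks}
\begin{enumerate}
\item The closest earlier result is due to Bender, Richmond and Wormald \cite{brw}. They showed that a
random $3$-connected triangulation has a $4$-connected component with about half of its vertices, and
deduced a cycle of that length from Hamiltonicity. Corollary~\ref{linear} follows the same plan, with
Proposition~\ref{condense} replacing the enumeration of $4$-connected cores. Jackson and Wormald
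\cite{jw} used Tutte cycles to obtain linear lower bounds in essentially $4$-connected planar graphs.
Longest cycles in sparse random planar graphs with a prescribed number of edges are studied in
\cite{km}.

\item Two other ideas are borrowed. The cutting argument in Proposition~\ref{condense} is a version
of the count of ``baby universes'' in random surfaces \cite{jm}. The passage from weighted
quadrangulations to planar graphs, at polynomial cost in probability, was used in \cite{cfgn} to study
the diameter.

\item Anastos and Frieze \cite{af} proved a law of large numbers for the longest cycle in $G(n,c/n)$
for large $c$, also by comparison with a path-packing parameter. There the paths are joined using
expansion, which planar graphs lack. The necks serve that purpose here.

\item The lower bound in Theorem~\ref{main} uses only that $F$ has few components. The proof therefore
shows that for every $\varepsilon>0$ there is $K$ such that, for large $n$ and with probability at
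least $1-\varepsilon$, every family of at most $n/K$ disjoint paths in $G_n$ has all but at most
$\varepsilon n$ of its vertices on a single cycle.
\end{enumerate}

Two questions remain open. The first is the value of $\alpha$, for which the proof gives no useful
numerical lower bound. The second concerns fluctuations. The size of the largest block has Airy-type
fluctuations of order $n^{2/3}$ \cite{gnr}, and it seems plausible that $\cyc(G_n)$ inherits them. A
proof along the present lines would need the errors above to be reduced from $o(n)$ to $o(n^{2/3})$.

\end{document}
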